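\documentclass[twocolumn,prb]{revtex4}
\usepackage{amsmath,amssymb}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\vS{\vec{S}}
\def\vs{\vec{s}}
\def\vn{\vec{n}}
\def\vm{\vec{m}}
\def\eeff{\eta_{\rm eff}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\stmt}[2]{\par\smallskip\noindent{\bf #1.} {\it #2}\par\smallskip}
\def\qed{\hfill$\Box$}

\begin{document}

\title{\bf Vanishing Magnetization under Generic Random Anisotropy
and a Universal Power-Law Bound for the Heisenberg Magnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional Heisenberg ferromagnet with random anisotropy is studied
by rigorous methods. We prove that the spontaneous magnetization vanishes at
every $T>0$ and every finite anisotropy strength, provided that the anisotropy
contains a generic admixture of higher even ranks, however weak or dilute.
This disorder does not couple to the magnetization, so the result is not
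contained in the Aizenman--Wehr theorem. We also prove, with no admixture
required, that the mean square of a quadrupolar order parameter decays at least
as $L^{-3/4}$ beyond the Imry--Ma length, for all $T\ge0$. It follows that the
effective exponent $\eta$ of the spin correlation must drift with size at weak
anisotropy and low temperature.
\end{abstract}
\maketitle

Quenched disorder that breaks a continuous symmetry is expected to destroy
long-range order below four dimensions.\cite{IM} For random fields this is a
theorem of Aizenman and Wehr,\cite{AW} which Dario, Harel and Peled made
quantitative for Gaussian disorder.\cite{DHP} These theorems control the
observable to which the disorder couples. In an amorphous magnet that observable
is not the magnetization, because the disorder respects time reversal.
Such a magnet is described by
\begin{align}
H&=-J\sum_{\langle ij\rangle}\vS_i\cdot\vS_j+\sum_i v_i(\vS_i),\label{ham}\\
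v_i(\vS)&=-D(\vn_i\cdot\vS)^2+W_i(\vS).\nonumber
\end{align}
Here $\vS_i$ are three-component unit vectors on a periodic
$L\times L\times L$ lattice, $J>0$, $0\le D<\infty$, and the axes $\vn_i$ are
independent and uniform on the sphere. The $W_i$ are continuous {\it even}
functions, $W_i(-\vS)=W_i(\vS)$. They are drawn independently of one another and
of the axes from a rotation-invariant distribution, and
$\|W_i\|=\max|W_i|$ has a finite second moment. The case $W=0$ is the model of
Harris, Plischke and Zuckermann (HPZ).\cite{HPZ} The term $W$ represents
anisotropy of higher rank, which is generated under renormalization and is
retained in the field theory.\cite{Fisher,Feldman}

The low-temperature phase of this model is controversial. Domain arguments
speak against ferromagnetism,\cite{PPR} and the one-loop functional
renormalization group gives quasi-long-range order (QLRO) with a universal
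exponent.\cite{Feldman} An extrapolation of the two-loop result casts doubt on
its survival in three dimensions.\cite{LW} Following simulations of a
discretized model by Fisch,\cite{Fisch} Itakura\cite{Itakura} found frozen QLRO
in the HPZ model up to $D/J\approx5$, with an exponent that appeared to depend
on $D/J$. He left open whether the order at weak anisotropy is QLRO or truly
long ranged. Later simulations disagree: Ruiz-Lorenzo, Dudka and Holovatch find
a phase of zero magnetization,\cite{RDH} whereas Garanin reports magnetic
ordering on cooling very large samples.\cite{Garanin} The applicability of the
domain argument has itself been disputed (see the review in Ref.~\onlinecite{RDH}).
We know of no earlier proof that an even random potential removes the
magnetization in three dimensions. The difficulty is seen in an
``asperomagnetic'' state whose spins cover a hemisphere uniformly. Its
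magnetization is $1/2$, yet no even function of one spin distinguishes it from
an isotropic state.

In the present work we exclude ferromagnetism for generic $W$, and we obtain a
power-law bound which also holds at $W=0$. We call $W$ {\it generic} if there
is a family $\mathcal F$ of even continuous functions with two properties.
First, its linear span is dense, in the norm $\|\cdot\|$, among all even
continuous functions. Second, if $w$ lies in the support of the distribution of
$W_i$ and $f\in\mathcal F$, then $w+tf$ lies in that support for all small
$t\ge0$. One example is a Gaussian potential with covariance
$\lambda^2\cosh(\vS\cdot\vS')$, with $\mathcal F$ the even spherical harmonics.
Another is a Poisson number of defects on each site, of mean $\epsilon$, each
contributing $a\cosh(\vec u\cdot\vS)$ with $\vec u$ uniform on the sphere and
$a$ uniform between $0$ and $\lambda$; here
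$\mathcal F=\{\cosh(\vec u\cdot\vS)\}$. Both are generic because all even
Legendre coefficients of $\cosh$ are positive. The parameters $\lambda>0$ and
$\epsilon>0$ may be arbitrarily small.

We write $\av{\cdots}$ for the thermal average, $[\cdots]$ for the sample
average, and $\beta=1/T$. The free energy $F$ is defined with the normalized
uniform measure for each spin. The magnetization per spin is $\vm$ for the whole
sample and $\vm_A$ for a cube $A$. When a field term $-h\sum_iS_i^z$ is added,
we set $g_L(h)=L^{-3}[F(0)-F(h)]$, an even convex function. Cutting the sample
into free cubes of side $r$ changes $g_L$ by $O(1/r+r/L)$. Hence
$g=\lim_Lg_L$ exists and is the same for free boundaries. The spontaneous
magnetization is $m_0=\lim_{h\downarrow0}g(h)/h$. We shall use the Efron--Stein
inequality:\cite{ES} the variance of a function of independent variables is at
most half the sum of the mean squared changes caused by resampling each one.

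\stmt{Theorem 1}{Let $W$ be generic. For every $T>0$ and $D\ge0$ we have
$m_0=0$. Moreover, at zero field and for cubes $A$ of side $r$,
\be
\lim_{r\to\infty}\Big[\sup_\tau\av{\vm_A^2}^\tau\Big]=0,\label{thm1}
\ee
where $\tau$ runs over all configurations of the spins outside $A$.
In particular $[\av{\vm^2}]\to0$ as $L\to\infty$.}

The proof uses two lemmas. For a set of sites $A$ and potentials
$w=(w_i)_{i\in A}$, let $\Phi_A(w)$ be the mean free energy when $v_i=w_i$ on
$A$ and all other potentials are averaged over. A rotation $R$ acts by
$(Rw)_i(\vS)=w_i(R^{-1}\vS)$. The {\it collar} of a cube of side $\ell$ consists
of the outside sites at distance less than $\ell$ from it, in the maximum norm.
The first lemma is the spin-wave estimate of Ref.~\onlinecite{AW}, in which the
use of two opposite twists goes back to Pfister.\cite{Pfister}

\stmt{Lemma 1}{Let $\Lambda$ be a cube of side $\ell\le L/3$. Suppose that the
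potentials are independent and that those in the collar have rotation-invariant
distributions. Then, with a numerical constant $C$, for all $w$ and $R$,
\be
|\Phi_\Lambda(Rw)-\Phi_\Lambda(w)|\le C(J\ell+|h|\ell^3).\label{twist}
\ee}

{\it Proof.} Let $R_\theta$ be the rotation by $\theta$ about the axis of $R$.
Put $\psi(\theta)=\Phi_\Lambda(R_\theta w)$ and
$\varphi_i=\max\{0,1-{\rm dist}(i,\Lambda)/\ell\}$. Rotating every potential by
$\pm\alpha\varphi_i$ leaves the distribution outside $\Lambda$ unchanged and
turns $\psi(\theta)$ into $\psi(\theta\pm\alpha)$. Rotating the spins by the
same angles restores the potentials and replaces $\vS_i\cdot\vS_j$ by
$\vS_i\cdot R_{\pm\alpha(\varphi_j-\varphi_i)}\vS_j$. We apply
$F'\le F+\av{H'-H}$ for both signs and add. The matrix $R_\delta+R_{-\delta}-2$
has norm at most $\delta^2$, and
$\sum_{\langle ij\rangle}(\varphi_i-\varphi_j)^2\le81\ell$. Therefore
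\[
\psi(\theta+\alpha)+\psi(\theta-\alpha)-2\psi(\theta)
\le81J\alpha^2\ell+108|h|\ell^3 .
\]
If $\theta$ minimizes $\psi$, the left side is at least
$\psi(\theta+\alpha)-\psi(\theta)$. Letting $|\alpha|\le\pi$ gives
(\ref{twist}). \qed

The second lemma is in the spirit of Borel's theorem on sums of exponentials.
Let $s=(\vs_i)_{i\in A}$ be unit vectors on a cube $A$. We call
$a(s)=\int\exp(\sum_i\vs_i\cdot\vec y_i)\,d\nu(y)$ a {\it Laplace transform} if
$\nu$ is a finite signed measure with bounded support.

\stmt{Lemma 2}{Let $c$ run over the assignments of $c_{ij}\in\{0,\pm1\}$ to the
bonds of $A$, and let the $a_c$ be Laplace transforms. If $\beta J>0$ and
\be
\sum_c\exp\Big(\beta J\sum_{\langle ij\rangle}c_{ij}\,\vs_i\cdot\vs_j\Big)a_c(s)=0
\label{borel}
\ee
for all $s$, then the coefficient $a_1$ belonging to $c_{ij}\equiv1$ vanishes.}

{\it Proof.} Since $a_1$ is real analytic, it suffices to treat $s$ with all
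$\vs_i$ near $\hat x$. Choose unit vectors $\vec u_i\perp\vs_i$ near $\hat y$ on
even sites and near $-\hat y$ on odd sites. Then
$\vec p_i=\vs_i-{\rm i}\vec u_i$ satisfies
${\rm Re}\,\vec p_i\cdot\vec p_j\ge1$ on every bond, the dot product being
bilinear. Set
\[
\vs_i(\zeta)=\tfrac12\big(\zeta\vec p_i+\zeta^{-1}\vec p_i^{\,*}\big).
\]
These are real unit vectors for $|\zeta|=1$, so (\ref{borel}) holds at
$s(\zeta)$ for all $\zeta\ne0$. In the half plane ${\rm Im}\,\zeta\ge1$ we have
$|a_c(s(\zeta))|\le Ce^{C|\zeta|}$ and
$\vs_i(\zeta)\cdot\vs_j(\zeta)=\zeta^2\vec p_i\cdot\vec p_j/4+O(1)$.
We solve (\ref{borel}) for $a_1$. In each remaining term all the coefficients
$c_{ij}-1$ are nonpositive, and at least one is $\le-1$. On the line
$\zeta=x+{\rm i}$ this gives
\[
|a_1(s(\zeta))|\le C\exp\big(-\beta Jx^2/4+C|x|\big).
\]
Carlson's theorem\cite{Titchmarsh} states that a function which is holomorphic
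and $O(e^{C|\zeta|})$ in a closed half plane, and decays exponentially along the
boundary line, is identically zero. Thus $a_1(s(\zeta))=0$ for all $\zeta\neq0$,
and $\zeta=1$ gives the claim. \qed

{\it Proof of Theorem 1.} Choose $h_n\downarrow0$, and $L_n\to\infty$ so fast
that $g_{L_n}(h_n)/h_n\to m_0$. By convexity
$[\av{S_i^z}]=g_L'(h)\ge g_L(h)/h$. Along this sequence, for any fixed cube $A$
of side $r$, we therefore have
\be
\liminf_n\,[\av{(m_A^z)^2}]\ge m_0^2 .\label{lower}
\ee

(i) {\it Local free energies become isotropic.} This step is the Aizenman--Wehr
argument. Fix $R$ and put $\Delta_A(w)=\Phi_A(Rw)-\Phi_A(w)$. Let $\Lambda$ be a
cube made of $k^3$ translates $A_j$ of $A$. By isotropy, the conditional
expectation of $\Delta_\Lambda(v)$ given the potentials on $A_j$ is
$\Delta_{A_j}(v)$. These variables are independent and identically distributed,
with mean zero. Bessel's inequality and Lemma 1 give
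\[
k^3[\Delta_A(v)^2]\le[\Delta_\Lambda(v)^2]\le C^2(Jkr+h_nk^3r^3)^2 .
\]
Letting $n\to\infty$ and then $k\to\infty$, we find $[\Delta_A(v)^2]\to0$. Also
$|\Delta_A(w)-\Delta_A(w')|\le2\sum_i\|w_i-w_i'\|$ for every $n$. Hence
$\Delta_A(w)\to0$ at {\it every} $w$ in the support of the distribution of
$(v_i)_{i\in A}$.

(ii) {\it Cumulants become isotropic.} Fix such a $w$ and functions
$f_i\in\mathcal F$. Replacing $w_i$ by $w_i+t_if_i$ changes the free energy by
$-T\ln\av{\exp(-\beta\sum_it_if_i(\vS_i))}$. This is holomorphic and uniformly
bounded for complex $t_i$ with $\sum_i|t_i|\,\|f_i\|<T/4$, and so is
$\Delta_A(w+tf)$. By genericity and (i), the latter tends to zero for all small
real $t_i\ge0$. By Montel's theorem and the identity theorem, all its
derivatives at $t=0$ tend to zero. We take the derivative of first order in each
$t_i$, which is a joint cumulant.

For $B\subset A$ let $\rho_B(s|w)$ be the thermal probability density of the
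spins in $B$. Define
\[
U(s|w)=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!
\Big[\prod_{B\in\mathcal P}\rho_B(s|w)\Big],
\]
where $\mathcal P$ runs over the partitions of $A$ and the average is over the
potentials outside $A$. We have shown that
\be
\int\prod_{i\in A}f_i(\vs_i)\,\big\{U(Rs|Rw)-U(s|w)\big\}\,ds\to0 .\label{cum}
\ee
The densities are bounded uniformly in $n$. By linearity and density,
(\ref{cum}) extends to all even continuous $f_i$.

(iii) {\it Correlations become isotropic.} Equation (\ref{cum}) mixes products
of thermal averages and is blind to the sign of each spin. Lemma 2 removes both
defects. Conditioning on the spins outside $B$ gives
\[
\rho_B=\exp\Big(\beta J\!\sum_{\langle ij\rangle\subset B}\!\vs_i\cdot\vs_j
-\beta\sum_{i\in B}w_i(\vs_i)\Big)\,a_B(s).
\]
Here $a_B$ is a Laplace transform: $\vec y_i$ is $\beta$ times the field acting
on $i$ from outside $B$, and $\nu$ is the distribution of these fields, weighted
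by the inverse of the conditional partition function. The support and the mass
of $\nu$ are bounded uniformly in $n$ and in the outside potentials. The same
form holds for $\rho_B(Rs|Rw)$. Products over disjoint blocks and sample averages
of such Laplace transforms are again Laplace transforms.

Pass to a subsequence along which the finitely many averaged measures converge
weakly. The braces in (\ref{cum}) then converge boundedly to
\[
X(s)=e^{-\beta\sum_iw_i(\vs_i)}\sum_{\mathcal P}
\exp\Big(\beta J\sum_{\rm uncut}\vs_i\cdot\vs_j\Big)a_{\mathcal P}(s).
\]
The inner sum runs over the bonds of $A$ not cut by $\mathcal P$, and each
$a_{\mathcal P}$ is a Laplace transform. Since $X$ is orthogonal to all products
of even functions, $\sum_\sigma X(\sigma s)=0$, where
$\sigma s=(\sigma_i\vs_i)$ and $\sigma_i=\pm1$. The $w_i$ are even, so their
factor cancels and this identity takes the form (\ref{borel}). The term
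$(\mathcal P,\sigma)$ has $c_{ij}=0$ on cut bonds and $c_{ij}=\sigma_i\sigma_j$
on the others. As $A$ is connected, $c_{ij}\equiv1$ occurs only for
$\mathcal P=\{A\}$ and constant $\sigma$. Lemma 2 yields
\[
a_{\{A\}}(s)+a_{\{A\}}(-s)=0 .
\]
Thus every subsequential limit of $[\rho_A(Rs|Rw)]-[\rho_A(s|w)]$ is odd under
reversal of all spins. We integrate against a bounded function $O$ of the spins
in $A$ with $O(-s)=O(s)$, and then average over $w$. Since $Rw$ and $w$ are
equally distributed,
\be
[\av{O(R^{-1}S)}]-[\av{O(S)}]\to0 .\label{iso}
\ee
Taking $O=(m_A^z)^2$ and using (\ref{lower}), we obtain
\be
\liminf_n\,[\av{\vm_A^2}]\ge3m_0^2 .\label{three}
\ee

(iv) {\it A block magnetization cannot exceed $m_0$.} Given $\delta>0$, fix
$h>0$ with $g(h)<h(m_0+\delta)$. Let $F_A(h\vec u)$ be the free energy of the
free cube in a field along the unit vector $\vec u$. Boundary spins change it by
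at most $6Jr^2$. By Chebyshev's inequality, for every $\tau$ the zero-field
thermal probability of $\vec u\cdot\vm_A>m_0+\delta$ is at most
\[
\exp\beta\big\{F_A(0)-F_A(h\vec u)+12Jr^2-hr^3(m_0+\delta)\big\}.
\]
The variance of $F_A$ is $O(r^3)$ by the Efron--Stein inequality, so this bound
tends to zero in probability as $r\to\infty$. Using a fine finite net of
directions $\vec u$ and letting $\delta\to0$, we get
\be
\limsup_{r\to\infty}\Big[\sup_\tau\av{\vm_A^2}^\tau\Big]\le m_0^2 .\label{upper}
\ee
At fixed $r$, the field $h_n$ changes the conditional density in $A$ by a factor
that tends uniformly to one. Hence (\ref{three}) and (\ref{upper}) give
$3m_0^2\le m_0^2$. So $m_0=0$, and (\ref{upper}) becomes (\ref{thm1}). Finally,
$\vm$ is the average of the translates of $\vm_A$, whence
$[\av{\vm^2}]\le[\av{\vm_A^2}]$. \qed

\smallskip
We turn next to the rate of decay, for which genericity is not needed. From here
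on $h=0$, $D>0$, and $C$ denotes numerical constants. Let
$K={\rm diag}(1,-1,0)$ and $\vec V(\vn)=K\vn-(\vn\cdot K\vn)\vn$, and define
\be
\Theta=\frac5{L^3}\sum_i(\vn_i\cdot\vS_i)\big(\vec V(\vn_i)\cdot\vS_i\big).
\ee
At fixed $\vS$, the average of $5(\vn\cdot\vS)(\vec V\cdot\vS)$ over $\vn$ is
$5(\frac13-\frac2{15})\vS\cdot K\vS=(S^x)^2-(S^y)^2$. Thus $\Theta$ is a
quadrupolar order parameter, measured through the torques on the axes.

\stmt{Theorem 2}{Let $[\|W_i\|^2]\le D^2$, which includes the HPZ model. For all
$T\ge0$ and $L\ge3$,
\be
[\av{\Theta^2}]\le C\Big(\frac\xi L\Big)^{3/4},\qquad
\xi=\Big(\frac{J+D+T}{D}\Big)^2 .\label{thm2}
\ee}

At $T=0$ any ground state may be used. For $D,T\lesssim J$ the length
$\xi\sim(J/D)^2$ is the Imry--Ma length. If the two-point function of the summand
of $\Theta$ behaves as $r^{-\mu}$, then (\ref{thm2}) says that $\mu\ge3/4$
everywhere in the phase diagram. In particular $\mu$ cannot tend to zero with
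$D$. Feldman obtained an exponent inequality and the value
$\mu\approx1.85(4-d)$, both to first order in $4-d$.\cite{Feldman} The closest
rigorous results are the power laws of Ref.~\onlinecite{DHP}, which also combine
spin waves with convexity. They assume Gaussian disorder and do not cover axes
of fixed strength.

{\it Proof.} (i) {\it Displacing the axes.} Let $T>0$ for the moment. The flow
of the vector field $\vec V$ is $\vn^{\,t}=e^{tK}\vn/|e^{tK}\vn|$. By
compactness there is a number $c_1$ with
$|\partial_t^2(\vn^{\,t}\cdot\vS)^2|\le2c_1$. For a pattern $k=(k_i)$, let
$\hat H(k)$ be the Hamiltonian with axes $\vn_i^{\,k_i}$, minus the constant
$c_1D\sum_ik_i^2$. It is concave in $k$, and so is its free energy $\hat F(k)$.
Hence $\Gamma(k)=-[\hat F(k)]$ is convex.

For a cube $\Lambda$ of side $\ell\le L/3$, and a background $k$ that vanishes on
$\Lambda$ and its collar, put
\[
\gamma(t)=\Gamma(k+t1_\Lambda)-\Gamma(k).
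\]
Let $b(\ell,t)$ be the supremum of $\gamma(t')$ over $|t'|\le t$ and over all
such cubes and backgrounds. We set $t_\ell=\ell^{-3/2}$ and
$b_\ell=b(\ell,t_\ell)$, and derive a recursion for $b_\ell$.

(ii) {\it Small displacements.} The rotation by $\pi/2$ about $\hat z$ sends $K$
to $-K$, and hence the distribution of $\vn^{\,t}$ to that of $\vn^{\,-t}$.
Lemma 1 therefore gives $|\gamma(t)-\gamma(-t)|\le CJ\ell$.

It remains to bound the even part of $\gamma$. The density of $\vn^{\,t}$ is
$\varrho_t(\vn)=|e^{-tK}\vn|^{-3}$. By the group property of the flow,
\[
\gamma''(t)=\int\omega(n)\prod_{i\in\Lambda}\varrho_t(\vn_i)\,d\vn_i .
\]
Here $\omega$ is the value of $-\partial_t^2\hat F$ at $t=0$, averaged over all
the disorder except the axes in $\Lambda$, and $\omega\ge0$ by concavity. Now
$\partial_t^2\ln\varrho_t$ equals $-6$ times a variance of the numbers
$1,-1,0$, so it is at least $-6$. Consequently
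$e^{3\ell^3t^2}\prod_i\varrho_t(\vn_i)$ is log-convex in $t$, and
$e^{3\ell^3t^2}\gamma''(t)$ is convex. A convex function is at most its mean over
a centered interval. For $|t|\le t_\ell/4$ this gives
\begin{align*}
\gamma''(t)&\le\frac{2e^{3/4}}{t_\ell}\int_{-t_\ell/2}^{t_\ell/2}\gamma''(u)\,du\\
&\le\frac{4e^{3/4}}{t_\ell^2}\{\gamma(t_\ell)+\gamma(-t_\ell)\}\le18\,\ell^3b_\ell ,
\end{align*}
where we used $\gamma(t)+\gamma(-t)=\int_{-t}^t(t-|u|)\gamma''(u)\,du$.
Adding the even and odd parts, we obtain
\be
b(\ell,t)\le CJ\ell+9t^2\ell^3b_\ell\qquad(0\le t\le t_\ell/4).\label{small}
\ee

(iii) {\it The recursion.} Divide a cube of side $144\ell$ into cubes of side
$\ell$, and sort these into eight classes by the parities of their coordinates.
A displacement $t$ of the large cube is the mean of eight patterns, each equal to
$8t$ on one class. Within a class no cube meets the collar of another, so its
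$72^3$ cubes can be displaced one after another. Convexity of $\Gamma$ gives
$b(144\ell,t)\le72^3\,b(\ell,8t)$. With $t=t_{144\ell}$ and (\ref{small}),
\[
b_{144\ell}\le CJ\ell+72\,b_\ell .
\]
Thus $b_{144\ell}/(144\ell)\le CJ+\frac12b_\ell/\ell$. Since
$b_1\le(1+c_1)D$, we have $b_\ell\le C(J+D)\ell$ whenever $\ell\le L/3$ is a
power of $144$.

For such $\ell$, place $\lfloor L/2\ell\rfloor^3$ cubes of side $\ell$ in the
sample, separated by gaps of at least $\ell$ sites. They fill at least $1/64$ of
the volume. The uniform pattern $\pm\kappa$, with $\kappa=t_\ell/64$, is the mean
over all translations of a pattern that is supported on these cubes and bounded
by $t_\ell$. By convexity again, $Y_\pm=\hat F(0)-\hat F(\pm\kappa)$ obeys
\be
[Y_\pm]\le C(J+D)L^3/\ell^2 .\label{gain}
\ee
This bound is uniform in $T$, so it also holds at $T=0$.

(iv) {\it From the free energy to $\Theta$.} The concave function $\hat H$ lies
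below its tangent, so $\hat H(\pm\kappa)\le H\mp\Omega\Theta$ with
$\Omega=2D\kappa L^3/5$. Hence
$\av{e^{\pm\beta\Omega\Theta}}\le e^{\beta Y_\pm}$. With
$Y=\max\{Y_+,Y_-,0\}$, the thermal probability of $\Omega|\Theta|>Y+u$ is at most
$2e^{-\beta u}$. It follows that $\Omega\av{\Theta^2}^{1/2}\le Y+2T$; at $T=0$
the tangent inequality gives this directly. The Efron--Stein inequality bounds
the variance of $Y_\pm$ by $CD^2L^3$. For $L\ge\xi$ we also have
$T\le DL^{3/2}$. With (\ref{gain}) we get
\[
[\av{\Theta^2}]^{1/2}\le C\big\{(\xi/\ell)^{1/2}+(\ell/L)^{3/2}\big\}.
\]
If $L\ge81\xi$, take for $\ell$ the largest power of $144$ not exceeding
$\xi^{1/4}L^{3/4}$. Then $\ell\le L/3$, and (\ref{thm2}) follows. If $L<81\xi$,
it holds because $\Theta$ is bounded. \qed

\smallskip
What does Theorem 2 imply for the exponent measured in simulations of the HPZ
model? The evidence for nonuniversality in Ref.~\onlinecite{Itakura} was that the
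quantity $\eeff$ defined by
\[
1+\eeff(L_1,L_2)=
\frac{\ln\big([\av{\vm^2}]_{L_1}/[\av{\vm^2}]_{L_2}\big)}{\ln(L_2/L_1)}
\]
depends on $D/J$ but not visibly on the sizes; a very slow flow was mentioned
there as the alternative. The following bounds decide between the two in the
weak-anisotropy limit.

\stmt{Corollary}{Under the hypotheses of Theorem 2, and with
$\varepsilon=D/J+(T/J)^{1/2}$,
\be
1-C\varepsilon L^2\le[\av{\vm^2}]
\le\frac13+C\varepsilon^{1/2}+C\Big(\frac\xi L\Big)^{3/8}.\label{cor}
\ee}

{\it Proof.} Let $\mathcal E=L^{-3}\sum_{\langle ij\rangle}|\vS_i-\vS_j|^2$. We
have $\av H\le F$, and we bound $F$ from above by confining every spin to the cap
$|\vS_i-\hat z|\le\delta$, of measure $\delta^2/4$. Since $[\|v_i\|]\le2D$,
\[
\tfrac12J[\av{\mathcal E}]\le4D+6J\delta^2+T\ln(4/\delta^2).
\]
For $0<T\le J$ the choice $\delta^2=T/J$ gives
$[\av{\mathcal E}]\le C\varepsilon$. At $T=0$ we let $\delta\to0$, and for $T>J$
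this bound is trivial. The lattice Poincar\'e inequality
$1-\vm^2\le L^2\mathcal E/16$ proves the left half of (\ref{cor}).

For the right half, let $Q^{ab}=L^{-3}\sum_iS_i^aS_i^b-\delta^{ab}/3$. Then
\[
\Theta-{\rm tr}\,KQ=L^{-3}\sum_{i,a,b}\chi^{ab}(\vn_i)S_i^aS_i^b ,
\]
where the $\chi^{ab}$ are bounded and have mean zero. Their Fourier coefficients,
normalized by $L^{-3}$, satisfy $[|\chi^{ab}_q|^2]\le CL^{-3}$. Let $\lambda_q$
be the eigenvalues of minus the lattice Laplacian. By the Parseval and Schwarz
inequalities, the sum is at most
\[
\sum_{a,b}\Big\{|\chi_0^{ab}|+
2\,\mathcal E^{1/2}\Big(\sum_{q\ne0}|\chi^{ab}_q|^2/\lambda_q\Big)^{1/2}\Big\}
\]
in absolute value. In three dimensions $L^{-3}\sum_{q\ne0}1/\lambda_q\le C$, so
$[\av{|\Theta-{\rm tr}\,KQ|}]\le C(L^{-3/2}+\varepsilon^{1/2})$. Five rotated
copies of $K$ span the traceless symmetric matrices. By isotropy, the matrix norm
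$|Q|$ therefore obeys $[\av{|Q|}]\le C[\av{|{\rm tr}\,KQ|}]$. Finally,
$\vm^2\le\frac13+|Q|$ by the Schwarz inequality for the spin components along
$\vm$. Theorem 2 completes the proof. \qed

\smallskip
Now fix $L_1<L_2$ and let $D/J\to0$ with $T\le D^2/J$. The left half of
(\ref{cor}) gives $1+\eeff(L_1,L_2)=O(D/J)$. The right half gives
$[\av{\vm^2}]\le1/2$ at a size $L_3$ equal to a large fixed multiple of
$(J/D)^2$, while $[\av{\vm^2}]\ge3/4$ at $L_1$. For small $D/J$ we thus have
\be
1+\eeff(L_1,L_3)\ge\frac{\ln(3/2)}{3\ln(J/D)} ,
\ee
which is larger by an unbounded factor. A line of states whose exponent depends
on $D/J$ but not on size cannot extend to $D\to0$.

Several questions are not settled here. Theorem 1 gives no rate and does not
cover $T=0$. Nor does it cover the HPZ model with $W$ exactly zero. For that
model it shows that any ferromagnetism would be destroyed by arbitrarily dilute
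and weak defects that respect all its symmetries, and the direct bound on
$\vm$ is (\ref{cor}). Neither theorem proves that QLRO exists, excludes
spin-glass order, or decides whether the asymptotic $\eta$ is universal. The
constants in (\ref{thm2}) and (\ref{cor}) are too large for a numerical
comparison with the data at $3\le D/J\le6$.

In summary, we have proved that the three-dimensional Heisenberg magnet with
generic random anisotropy has no magnetization at any positive temperature,
however weak the anisotropy and whatever the boundary condition. Of the two
candidates for the weak-anisotropy phase, true long-range order is thereby ruled
out for this class. For the HPZ model itself, quadrupolar order decays beyond the
Imry--Ma length with an exponent of at least $3/4$, independently of $D$ and $T$.
At weak anisotropy and low temperature, the effective magnetic exponent
necessarily changes with size.

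\end{document}
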